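# On fibers and mirrors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth Fano variety and $D$ an anticanonical divisor whose complement is a really full rank, sub-peelable cluster variety. Let $W$ be the Gross–Hacking–Keel–Kontsevich potential on the dual cluster variety $U$. We prove that the wrapped Fukaya category of a general fiber of $W$ is equivalent to coherent sheaves on the Calabi–Yau variety $D$. Compatibly, the partially wrapped category of $(U,W)$ is equivalent to coherent sheaves on $X$.

In particular, we obtain homological mirror symmetry at the large complex structure limit for anticanonical hypersurfaces in flag varieties, in smooth Fano Schubert and Richardson varieties, and in wonderful compactifications. Generation comes from a theorem about an arbitrary function on an arbitrary affine log Calabi–Yau variety.

**Contents.** 1. Introduction. 2. Fibers of Landau–Ginzburg models. 3. Cluster algebra. 4. Liouville geometry. 5. Mirror symmetry.

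## 1. Introduction

Mirror symmetry for a Fano variety $X$ with anticanonical divisor $D$ is expected to have three parts [Au]. The complement $X\setminus D$ should be mirror to an affine variety $U$, the variety $X$ to a function $W:U\to\mathbb C$, and the Calabi–Yau variety $D$ to a fiber of $W$. This is known for toric pairs [Ab1, Ku, GS] and for surfaces [AKO, HK]. Hu and Shende recently proved the first part for a large class of cluster varieties [HS1, HS2]; see also [Hl] for acyclic seeds. But the projective Calabi–Yau varieties of the subject, such as hypersurfaces in flag varieties [BCKS], appear only in the boundary.

In this article we prove the other two parts, for every Fano compactification of the really full rank varieties in their class.

We fix notation. Let $\widetilde B$ be an $n\times m$ extended exchange matrix with skew-symmetrizable mutable part, where $n\ge2$. Let $U$ be the spectrum of its upper cluster algebra, with frozen variables inverted. The initial cluster $x_1,\dots,x_n$ gives a torus $T\subset U$ with character lattice $M$ and cocharacter lattice $N$. We write $\varepsilon_l\in M$ for the exponent of $x_l$, and $e_l\in N$ for the dual basis. The columns of $\widetilde B$ are vectors $m_1,\dots,m_m\in M$.

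Put
$$
\mathbb C[N]^{(k)}=\operatorname{span}\{z^v(1+z^{-e_k})^{\langle m_k,v\rangle}: v\in N\},\qquad
\check U=\operatorname{Spec}\Big(\mathbb C[N]\cap\bigcap_k\mathbb C[N]^{(k)}\Big).
$$

We assume throughout that $\widetilde B$ is *really full rank*, meaning that the $m_k$ are part of a basis of $M$, and *sub-peelable* [HS2, Definition 1.1]. The latter class contains the sink-recurrent seeds of [HS1]. Then $\check U$ is the Fock–Goncharov dual $\mathcal X(\widetilde B^\vee)$, by [GHK, Theorem 3.9] and [HS1, §3.6]. We use sub-peelability only through the following result.

**Theorem 1.1** ([HS2, Theorem 1.7 and Lemma 2.2], with [HS3]). *The seed has a reddening sequence, $U$ and $\check U$ are smooth affine varieties, and $\operatorname{Fuk}(U)\simeq\operatorname{Coh}(\check U)$ for the Stein structure on $U$.*

A *Fano compactification* of $\check U$ is a smooth Fano variety $X\supset\check U$ such that $D=X\setminus\check U$ is a reduced anticanonical divisor. Each component $D_i$ determines $d_i\in M$, by asking that $z^v$ have a pole of order $\langle d_i,v\rangle$ along $D_i$. Following [GHKK], the potential is the sum of the corresponding theta functions:
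$$W=\sum_i\vartheta_{d_i}\in\mathcal O(U).$$
Write $F$ for a general fiber of $W$, and $\operatorname{Fuk}(U,W)$ for the category stopped at $F$. There are an Orlov functor $J$ and a stop removal functor $q$.

**Theorem 1.2.** *For every Fano compactification $(X,D)$ of $\check U$, there is a commutative diagram whose vertical arrows are equivalences:*
$$
\begin{array}{ccccc}
\operatorname{Fuk}(F)&\xrightarrow{\ J\ }&\operatorname{Fuk}(U,W)&\xrightarrow{\ q\ }&\operatorname{Fuk}(U)\\
\downarrow&&\downarrow&&\downarrow\\
\operatorname{Coh}(D)&\xrightarrow{\ i_*\ }&\operatorname{Coh}(X)&\xrightarrow{\ \mathrm{res}\ }&\operatorname{Coh}(\check U).
\end{array}
$$
*The middle arrow sends the positive real locus $L_+$ to $\mathcal O_X$.*

We do not assume that $D$ has normal crossings, that $W$ is tame, or that its critical points are isolated. In particular, we cannot prove generation by counting thimbles. We use instead a result which does not involve clusters. Call a smooth affine variety *log Calabi–Yau* if it is equipped with a nowhere vanishing algebraic volume form having at most logarithmic poles at infinity.

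**Theorem 1.3.** *Let $W$ be a nonconstant regular function on any log Calabi–Yau variety $U$, with general fiber $F$. Let $\mathcal P\subset\operatorname{Fuk}(F)$ be the thick subcategory generated by the image of the left adjoint $J^L$. Then the restricted Yoneda functor $\operatorname{Fuk}(F)\to\operatorname{Mod}\mathcal P$ is fully faithful.*

For a Lefschetz fibration, $\mathcal P$ is generated by the vanishing cycles. So this is a relative of the Koszul duality proved for certain Milnor fibers by Lekili and Ueda [LU].

Theorem 1.2 is proved in three steps. First we wrap $L_+$ while keeping it away from the zeros of finitely many theta functions. Positivity of intersection with these zeros forces its Floer algebra to be the anticanonical ring of $X$. Next, Theorem 1.1 and Poincaré duality exhibit $\operatorname{Coh}(X)$ as an orthogonal summand of $\operatorname{Fuk}(U,W)$. Finally, Theorem 1.3 shows that any other summand would disconnect $\operatorname{Fuk}(F)$, and it then identifies $\operatorname{Fuk}(F)$ itself.

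Several ingredients are borrowed. Our Lagrangians are modeled on the tropical sections of Abouzaid [Ab1] and Hanlon [Ha], and we discard small monomials as Mikhalkin does [Mi]. Filtering by intersection with a divisor is Seidel's idea [Se]. Pascaleff [Pa] computed mirror rings from sections, and Pomerleano [Pom] deduced generation from connectedness. The extension class in §5.3 plays the role of a Massey product of Polishchuk [Pol].

We turn to examples. Every braid variety occurs as $\check U$, by the proof of [HS1, Corollary 1.2].

**Example 1.4.** A projected Richardson variety in $G/P$ has an open stratum which is a braid variety [CGGLSS], and its complement is anticanonical [KLS]. So Theorem 1.2 applies whenever the variety is smooth and Fano. This includes all smooth Fano Schubert varieties. For a Grassmannian, $D$ is cut out by the product of the cyclically consecutive Plücker coordinates.

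**Example 1.5.** The wonderful compactification of an adjoint group is Fano. Its boundary and two opposite families of Schubert divisors sum to an anticanonical divisor [BK, §6.1]. The complement is isomorphic to the open double Bruhat cell, the product of a torus and a braid variety. For $\mathrm{PGL}_2$, we get the degenerate quartic $\{ad(ad-bc)=0\}\subset\mathbb P^3$.

With no mutable variables, we recover the smooth Fano case of [GS]. We do not treat smoothings of $D$, which should be mirror to compactifications of $F$.

## 2. Fibers of Landau–Ginzburg models

In this section $U$ is any log Calabi–Yau variety, with volume form $\Omega$. We write $\operatorname{Fuk}$ for perfect modules over the partially wrapped category of [GPS2]. Coefficients are in $\mathbb C$, gradings come from $\Omega$, and the background class is trivial. For a cluster variety we take $\Omega=\bigwedge d\log x_l$, which gives the grading used in [HS1, HS2].

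### 2.1. The Liouville pair

*Definable* will refer to the Pfaffian closure of the real field, which is o-minimal [Sp]. It contains $\exp$, $\log$ and a smooth regularized maximum $\operatorname{rmax}$.

**Lemma 2.1.** *Let $\phi_1,\dots,\phi_r$ be smooth definable exhausting functions on a smooth affine variety, and let $W$ be regular. Outside some compact set, no nontrivial nonnegative combination of the $d\phi_\alpha$ vanishes. There is $\ell_0$ such that, where $\log|W|\ge\ell_0$, no nontrivial nonnegative combination of the $d\phi_\alpha$ and $d\log|W|$ vanishes.*

*Proof.* Otherwise, curve selection gives a definable arc of such points along which all the functions concerned tend to $+\infty$. By monotonicity, their derivatives along the arc are eventually all positive. ∎

Let $\phi_{\rm Euc}$ be the squared norm for a closed embedding of $U$. There is a finite set $S\ni0$ such that, over each compact subset of $\mathbb C\setminus S$, the map $W$ is a submersion both on $U$ and on all large level sets of $\phi_{\rm Euc}$ [Jel].

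Let $\phi$ be strictly plurisubharmonic, and equal to $\phi_{\rm Euc}$ plus a constant outside a compact set. Let $h$ be convex, zero below $\ell_0$, and of slope one above $\ell_0+1$. Put
$$
\Phi=\phi+b\,h(\log|W|),\quad \lambda=d^c\Phi,\quad E=\{\Phi\le b\,h(\log R_0)\},\quad F_\theta=\partial E\cap\{\arg W=\theta,\ \phi\le c\}.
$$
We choose $R_0$, then $c$, then $b$ to be large. By Lemma 2.1 the critical points of $\Phi$ stay in a fixed compact set, so $E$ is a Liouville domain for $U$. As $b\to\infty$, the hypersurface $F_\theta$ converges to the Stein domain $\{W=R_0e^{i\theta},\ \phi\le c\}$, and the Reeb direction along it converges to parallel transport.

This is the usual pair of a Landau–Ginzburg model, and it is independent of choices up to deformation; compare [Jef]. Put
$$\mathcal C=\operatorname{Fuk}(U,W)=\operatorname{Fuk}(E,F_\pi),\qquad \mathcal E=\operatorname{Fuk}(F).$$
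We will use the following facts.

**(F1)** The categories $\mathcal C$ and $\mathcal E$ are smooth, so their modules with finite-dimensional values are representable. The functor $q$ is the quotient by the image of $J$. The stop may be replaced by its core [GPS2].

**(F2)** The loop $F_\theta$ is a swap, so $J$ is spherical [Sy, Theorem 1.3]. In particular $\ker J^L=\ker J^R$, so the left and right orthogonals of $\ker q$ coincide. There are exact triangles
$$\sigma\xrightarrow{\,s\,}\mathrm{id}_{\mathcal C}\to JJ^L,\qquad J^LJ\to\mathrm{id}_{\mathcal E}\to\mu[2].$$
Here $\sigma$ and $\mu$ are transport once counterclockwise around the loop, and $\mu$ is graded using $\Omega/d\log W$.

To check the shift, note that this grading gives $\sigma J\simeq J\mu$. For any adjunction, the splitting of $J\to JJ^LJ$ identifies $\sigma J[2]$ with $J$ applied to the cone of the counit.

**(F3)** If $V$ is a connected log Calabi–Yau variety, then $HH^0(\operatorname{Fuk}V)$ has no idempotents other than $0$ and $1$.

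Indeed, this ring is $SH^0(V)$ by [Ga, GPS2]. By [GP, Theorem 1.1], the action filtration gives a multiplicative spectral sequence starting from the logarithmic cohomology of a normal crossings compactification. A loop around a component where the volume form has pole order $a_i\le1$ has degree $2(1-a_i)$. So the first page vanishes in negative degrees. In degree zero it is a reduced ring of Stanley–Reisner type, with action zero part $\mathbb C$. Thus $\operatorname{gr}SH^0(V)$ is a subring of this reduced ring, and an idempotent must have action zero.

The general fiber $F$ is log Calabi–Yau, with the residue form $\Omega/dW$.

### 2.2. A degree bound

**Lemma 2.2.** *For graded conical Lagrangians $K,K'$ in a log Calabi–Yau variety, $HW^*(K,K')$ is bounded below in degree.*

*Proof.* Use McLean's normal form near a normal crossings divisor at infinity ([Mc], [GP, §2]). Near each stratum there are commuting Hamiltonian circle actions $\xi_i$ rotating the normal directions. The wrapping Hamiltonian is a function of their moment maps. Its time $t$ flow is
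$$p\mapsto\exp\Big(t\sum_i w_i(p)\,\xi_i\Big)\,p,\qquad w_i\ge0,$$
where the $w_i$ are functions of the moment maps.

The derivative of this flow is the derivative of a torus element composed with a shear along the isotropic orbit directions. A shear changes the phase of a Lagrangian plane by a bounded amount. Each full turn of $\xi_i$ contributes $2(1-a_i)$ to the degree, and what remains of the torus element ranges over a compact set. So a chord has degree
$$\frac t\pi\sum_i(1-a_i)\,w_i+O(1),$$
with error independent of $t$. Since $a_i\le1$, this is bounded below. ∎

**Lemma 2.3.** *For $K,K'\in\mathcal E$, the groups $\operatorname{Hom}^*(\mu^kK,K')$ are bounded below in degree, uniformly in $k\ge0$.*

*Proof.* We may assume that $K,K'$ are Lagrangians. The variety $V=W^{-1}(\mathbb C\setminus S)$ is log Calabi–Yau for $\Omega|_V$. Up to deformation, it is a bundle of Liouville manifolds over $\mathbb C\setminus S$. Transport $K,K'$ along a ray $\gamma$ from a point of $S$ to infinity, obtaining Lagrangians $\widetilde K,\widetilde K'\subset V$.

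The group $HW^*(\widetilde K,\widetilde K')$ splits according to homotopy classes of paths from $\gamma$ to itself. Each summand is computed over the universal cover of the base, where the bundle is trivial. Consider the class which turns $k$ times around infinity. It contains exactly one chord of $\gamma$, of degree zero for $d\log W$. By the Künneth theorem [GPS2], its summand is $\operatorname{Hom}^*(\mu^kK,K')$. Now apply Lemma 2.2 to $V$. ∎

### 2.3. Proof of Theorem 1.3

For $K\in\mathcal E$, the second triangle of (F2) gives a sequence
$$K\to\mu K[2]\to\mu^2K[4]\to\cdots.$$
Let $K_\infty\in\operatorname{Ind}\mathcal E$ be its colimit.

The fiber of each arrow lies in $\mathcal P$, so the fiber $K_{\mathcal P}$ of $K\to K_\infty$ lies in $\operatorname{Ind}\mathcal P$. The functor $J$ kills each arrow, because $J$ of the counit is a split epimorphism. So $K_\infty$ is right orthogonal to $\mathcal P$. It follows that
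$$\operatorname{Hom}_{\operatorname{Mod}\mathcal P}(K,K')=\operatorname{Hom}(K_{\mathcal P},K').$$

It remains to see that $\operatorname{Hom}(K_\infty,K')=0$. This complex is the homotopy limit of the $\operatorname{Hom}(\mu^kK,K')[-2k]$. By Lemma 2.3, in each fixed degree these have no cohomology once $k$ is large. ∎

**Corollary 2.4.** *Suppose that $F$ is connected, and that $\mathcal C=\mathcal C_1\oplus\mathcal C_2$ is an orthogonal decomposition preserved by $\sigma$. Then $J^L$ vanishes on one of the summands.*

*Proof.* The functor $JJ^L$ preserves both summands. By adjunction, $J^L\mathcal C_1$ and $J^L\mathcal C_2$ are orthogonal, so $\operatorname{Mod}\mathcal P$ is a product. By Theorem 1.3, projection to the first factor restricts to an idempotent in $HH^0(\mathcal E)$. It is $1$ on $J^L\mathcal C_1$ and $0$ on $J^L\mathcal C_2$. Apply (F3) to $F$. ∎

## 3. Cluster algebra

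### 3.1. Theta functions

For a Laurent polynomial $f=\sum c_dx^d$, put $f^{\rm trop}(v)=\max_{c_d\ne0}\langle d,v\rangle$. Call $f$ *positive* if all $c_d\ge0$.

Let $T_k\subset U$ be the torus of the seed mutated at $k$. Its new variable is
$$x_k'=x_k^{-1}x^{[-m_k]_+}(1+x^{m_k}).$$
Let $\mathsf C=\{v:\langle m_k,v\rangle\le0\text{ for all }k\}$ be the initial cluster chamber in $N_{\mathbb R}$. Let $\mathsf C_k$ be the adjacent chamber across the wall $m_k^\perp$. The union $\mathsf C\cup\mathsf C_k$ is a neighborhood of the relative interior of that wall.

Since the seed has full rank and a reddening sequence, the full Fock–Goncharov conjecture holds on both sides [GHKK, Theorem 0.3 and Proposition 0.7]. We need two consequences.

**(C1)** The ring $\mathcal O(U)$ has a basis of positive Laurent polynomials $\vartheta_d$, $d\in M$, containing the cluster variables. The monomial $x^d$ occurs in $\vartheta_d$. Mutation invariance of theta functions [GHKK, Proposition 3.6] gives
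$$
\vartheta_d^{\rm trop}(v)=\langle d,v\rangle\ \text{ on }\mathsf C,\qquad
\vartheta_d^{\rm trop}(v)=\langle d,v\rangle+[-\langle d,e_k\rangle]_+\langle m_k,v\rangle\ \text{ on }\mathsf C_k.
$$

**(C2)** The ring $\mathcal O(\check U)$ has a theta basis $\check\vartheta_v$, $v\in N$. By valuative independence and theta reciprocity [CMMM], the pole order of $\sum c_v\check\vartheta_v$ for the monomial valuation $d\in M$ is $\max_{c_v\neq0}\vartheta_d^{\rm trop}(v)$.

The volume form of $\check U$ has a pole of some order $a_i\le1$ along $D_i$. The effective divisor $\sum(1-a_i)D_i$ is principal, hence zero. So each $D_i$ is a pole of the volume form, and is therefore a monomial valuation [GHK, §1]. Now (C2) gives
$$
h^0(X,jD)=\#\{v\in N:W^{\rm trop}(v)\le j\}\qquad(j\ge0).\tag{1}
$$
In particular, $W^{\rm trop}(v)>0$ for $v\ne0$.

**Lemma 3.1.** *The general fiber of $W$ is connected.*

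*Proof.* Otherwise $W|_T=g\circ W'$, where $W'$ maps $T$ dominantly to a smooth affine curve and $g$ has degree $e\ge2$. The curve must be $\mathbb G_m$ or $\mathbb A^1$. In the first case $W'$ is a monomial, so $W^{\rm trop}$ vanishes on a hyperplane. This is impossible, since $n\ge2$. In the second case all values of $W^{\rm trop}$ on $N$ are divisible by $e$. This contradicts (1), because $h^0(X,jD)$ is eventually strictly increasing. ∎

### 3.2. Recognizing the anticanonical ring

Fix a finite set $\mathscr F$ of positive functions generating $\mathcal O(U)$. We require it to contain $W$ and all the $\vartheta_{d_i}$, $x_l$, $\vartheta_{-\varepsilon_l}$ and $x_k'$.

The tropicalizations of the variables of the $k$th mutated cluster define a bijection $N\to\mathbb Z^n$. Write $v+_kw$ for addition in these coordinates.

**Proposition 3.2.** *Let $R$ be a unital associative algebra with basis $\theta_v$, $v\in N$. Suppose that in every product $\theta_v\theta_w$:*

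*(a) $\theta_p$ occurs only if $f^{\rm trop}(p)\le f^{\rm trop}(v)+f^{\rm trop}(w)$ for all $f\in\mathscr F$;*

*(b) $\theta_{v+w}$ has coefficient $1$;*

*(c) $\theta_{v+_kw}$ has nonzero coefficient, for every $k$.*

*Then there is an isomorphism $\rho:R\to\mathcal O(\check U)$ which carries $R_j=\operatorname{span}\{\theta_v:W^{\rm trop}(v)\le j\}$ onto $H^0(X,jD)$ for all $j\ge0$.*

*Proof.* By (a) for the $x_l$, and by (b), lexicographic leading terms multiply. So $R$ is a domain.

*Embedding in a Laurent ring.* Let $w\in\mathsf C$, and let $\theta_p$ occur in $\theta_w\theta_v$. Applying (a) to $x_l$ and $\vartheta_{-\varepsilon_l}$ gives
$$
-\vartheta_{-\varepsilon_l}^{\rm trop}(v)\le\langle\varepsilon_l,p-w\rangle\le\langle\varepsilon_l,v\rangle.\tag{2}
$$
Thus $p-w$ lies in a bounded set depending only on $v$. If also $v\in\mathsf C$, then $p=v+w$. So the $\theta_v$ with $v\in\mathsf C$ span a copy of $\mathbb C[\mathsf C\cap N]$.

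For any $v$, and $w$ deep in $\mathsf C$, the product $\theta_w\theta_v$ lies in this subalgebra. It therefore commutes with $\theta_w$, and cancellation shows that $\theta_v$ commutes with $\theta_w$. It follows that $R$ is commutative, and that it has an embedding $\rho:R\to\mathbb C[N]$ with $\rho(\theta_v)=z^v$ for $v\in\mathsf C$.

*The adjacent chamber.* Let $v,w\in\mathsf C_k$, and let $\theta_p$ occur in $\theta_v\theta_w$. By (a) and (C1), $p=v+w-ae_k$ with $a\ge0$. The convex function $\vartheta_{-\varepsilon_k}^{\rm trop}$ dominates its linear piece $m_k-\varepsilon_k$ on $\mathsf C_k$, and $\langle m_k,e_k\rangle=0$. So (a) also gives $a\le0$. Hence $\theta_v\theta_w=\theta_{v+w}$.

Choose $v_k\in N$ with $\langle m_l,v_k\rangle=-\delta_{lk}$. Take $w$ deep in the wall $\mathsf C\cap\mathsf C_k$, and put $p_0=w-v_k\in\mathsf C_k$. By (2) and (C1), only $\theta_w$ and $\theta_{w-e_k}$ can occur in $\theta_{v_k}\theta_{p_0}$. The formula for $x_k'$ shows that $w-e_k=v_k+_kp_0$. So (b) and (c) give
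$$\rho(\theta_{p_0})=z^{p_0}(1+c_kz^{-e_k}),\qquad c_k\ne0.$$
After rescaling $\rho$ by a character of $N$, we may assume that all $c_k=1$.

For any $p\in\mathsf C_k$, the vector $p-\langle m_k,p\rangle p_0$ is a difference of two lattice points of the wall. Hence $\rho(\theta_p)$ is a scalar multiple of $z^p(1+z^{-e_k})^{\langle m_k,p\rangle}$. Thus $\rho(\theta_p)\in\mathbb C[N]^{(k)}$ for all $p\in\mathsf C\cup\mathsf C_k$.

*Regularity.* Let $v$ be arbitrary, and take $w$ deep in the wall. By (2), all terms of $\theta_w\theta_v$ are indexed by $\mathsf C\cup\mathsf C_k$. Since $z^w$ is a unit of $\mathbb C[N]^{(k)}$, we get $\rho(\theta_v)\in\mathbb C[N]^{(k)}$. Hence $\rho(R)\subset\mathcal O(\check U)$.

*Poles.* Take $w$ deep in $\mathsf C$, and apply (a) to $\theta_w\theta_v$ with $f=\vartheta_{d_i}$. Every monomial $z^p$ of $\rho(\theta_v)$ then satisfies $\langle d_i,p\rangle\le\vartheta_{d_i}^{\rm trop}(v)$. So $\rho(R_j)\subset H^0(X,jD)$, and (1) gives equality. These spaces exhaust $\mathcal O(\check U)$. ∎

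## 4. Liouville geometry

We write $T_s$ for any of the tori $T,T_1,\dots,T_m$, and $L_+$ for their common positive real locus. In this section we prove the following.

**Proposition 4.1.** *The pair of §2.1 has models $(E,\lambda,F_\theta)$, depending smoothly on a large parameter $b$, with the following structure. There are a compact set $\mathcal K\subset T$, independent of $b$, on which no $f\in\mathscr F$ vanishes, and exact Lagrangians $L^t\subset E\cap\operatorname{int}\mathcal K$, $t\in\mathbb R$, with $L^0=L_+\cap E$, such that:*

**(P1)** *The domain $E$ is a sublevel set of a function $\Phi$. Outside $\mathcal K$, this function is strictly plurisubharmonic and $\lambda=d^c\Phi$.*

**(P2)** *Each $L^t$ is conical near $\partial E$. The isotopy is positive there, with speed bounded below.*

**(P3)** *Let $\arg_tf$ be the lift of $\arg f$ to $L^t$ which is continuous in $t$ and zero at $t=0$. Every point of $L^t\cap L^{t'}$, $t>t'$, has a label $v\in N$ such that*
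$$\arg_tf-\arg_{t'}f=2\pi f^{\rm trop}(v)\quad\text{for all }f\in\mathscr F.$$
*Moreover $2\pi W^{\rm trop}(v)\le(t-t')(1+O(1/b))$. At points of $\partial E$, we have $2\pi W^{\rm trop}(v)=(t-t')(1+O(1/b))$.*

**(P4)** *On $\partial L^t$, the angle $\theta$ indexing the hypersurfaces $F_\theta$ is $t(1+O(1/b))$.*

**(P5)** *Each $T_s$ contains a Liouville domain $(E_s,\lambda_s)$ which satisfies (P1) and agrees with $(E,\lambda)$ on $\mathcal K$. The pair $(E_s,L^0)$ is deformation equivalent to a cotangent disk bundle of $(S^1)^n$ and a fiber.*

### 4.1. A potential

Let $u=\log|x|\in N_{\mathbb R}$. For $f=\sum c_dx^d$ in $\mathscr F$, put $\|f\|=\sum c_d|x^d|$. Define
$$\mathcal N_\eta=\{|f|\ge\eta\|f\|\text{ for all }f\in\mathscr F\}\subset T.$$
On $\mathcal N_{1/8}$, both $\log|W|$ and $\phi_0=\sum_f\log(1+|f|^2)$ grow linearly in $|u|$.

Let $\mathscr D\subset M\setminus0$ consist of the nonzero exponents of the $f\in\mathscr F$, and the differences of distinct exponents of each $f$. Put
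$$
\psi=\sum_{d\in\mathscr D}\sqrt{1+\langle d,u\rangle^2},\qquad
\phi_1=\operatorname{rmax}\big(\phi_0,\ c_1\phi_0+\psi+c_2\log|x_1\cdots x_m|+c_3\big).
$$
For $c_2$ large, the second argument tends to $-\infty$ along $U\setminus T$. So $\phi_1$ is a smooth, strictly plurisubharmonic exhaustion of $U$, of logarithmic growth.

For $c_1,c_3$ large, $\phi_1$ equals the second argument on $\mathcal N_{1/8}$. There its Levi form is bounded below by a positive multiple of $(1+|u|)^{-3}$, and bounded above, relative to the flat metric of $T$.

Let $r_i$ generate the rays of the hyperplane arrangement $\mathscr D$, normalized by $W^{\rm trop}(r_i)=1$. All $f^{\rm trop}$ are linear on the cones of this arrangement. Say that $u$ is *$y$-deep for $r_i$* if
$$\operatorname{sgn}\langle d,r_i\rangle\cdot\langle d,u\rangle\ge y\quad\text{for all }d\in\mathscr D\text{ with }\langle d,r_i\rangle\ne0.$$
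For $y>0$, the rays for which $u$ is $y$-deep lie in a common cone. Every $u$ is $c|u|$-deep for some ray, where $c>0$ is a constant: expand $u$ in the rays of a cone and take the largest coefficient.

On $L_+$, each summand of $\phi_1$ is a convex function of $u$. Let $\kappa_i$ be the asymptotic slope of $\phi_1$ in the direction $r_i$, and put $\delta_i=\kappa_i-\partial_{r_i}\phi_1$. Each summand contributes nonnegatively to $\delta_i$. At depth $y$, the function $\phi_0$ contributes $O(e^{-y})$, while the contribution of $\psi$ is explicit. This gives
$$
u\text{ is }y\text{-deep for }r_i\ \Rightarrow\ \delta_i=O(y^{-2}),\qquad
\delta_i\le y^{-2}\ \Rightarrow\ u\text{ is }cy\text{-deep for }r_i,\tag{3}
$$
for large $y$, after decreasing $c$.

Let $x^{(s)}$ be the product of the mutable variables of $T_s$, and put
$$\phi_s'=\operatorname{rmax}\big(\phi_1,\ \tfrac12\phi_0-\eta\log|x^{(s)}|-c_4\big).$$
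For $\eta$ small and $c_4$ large, this is a strictly plurisubharmonic exhaustion of $T_s$ which equals $\phi_1$ on $\mathcal N_{1/8}$.

Take $\phi_{\rm Euc}=\sum_f|f|^2$. Choose $\ell_0$ by Lemma 2.1 for $\{\phi_1,\phi_{\rm Euc}\}$ on $U$. Enlarge it to work on each $T_s$ for $\phi'_s$ and the sum of the squared logarithms of the absolute values of the cluster variables.

Now fix a large $\ell$, and put
$$\mathcal K=\mathcal N_{1/8}\cap\{\log|W|\le\ell^2+2\},\qquad \phi=\operatorname{rmax}(\phi_1,\phi_{\rm Euc}-c_5).$$
Here $c_5$ is so large that $\phi=\phi_1$ on $\mathcal K$. Since $d\phi$ is a convex combination of $d\phi_1$ and $d\phi_{\rm Euc}$, the number $\ell_0$ works for $\phi$ too. We take $\log R_0=\ell^2$.

### 4.2. Discarding small monomials

Let $\chi$ be a cutoff equal to $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For $f=\sum c_dx^d\in\mathscr F$, put
$$
\tilde f=\sum_dc_dx^d\prod_{d'}\chi\big(\ell^{-1/2}\langle d'-d,u\rangle\big),
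$$
where $d'$ runs over the exponents of $f$. Then $\tilde f=f$ unless $|u|\ge c\ell^{1/2}$. The function $(\tilde f-f)/\|f\|$ and its derivatives in logarithmic coordinates are $O(e^{-\ell^{1/2}})$.

Suppose $u$ is more than $2\ell^{1/2}$-deep for $r_i$. Then only exponents maximizing $r_i$ survive, and their cutoffs are constant in the direction $r_i$. So $\tilde f$ is locally homogeneous of weight $f^{\rm trop}(r_i)$ under the complex flow of $r_i$.

Let $\zeta$ be a conjugation-invariant cutoff with bounded derivatives, supported in $\mathcal K$ and equal to $1$ on $\mathcal N_{1/4}\cap\{\log|W|\le\ell^2+1\}$. Put
$$
\tilde\phi=\phi+c_1\zeta\sum_f\log\frac{1+|\tilde f|^2}{1+|f|^2},\qquad W_1=W+\zeta(\widetilde W-W),
$$
$$
\Phi=\tilde\phi+b\,h(\log|W_1|),\qquad \lambda=d^c\tilde\phi+b\,h'(\log|W_1|)\,d\arg W_1.
$$
Define $E$ and $F_\theta$ from these as in §2.1.

On $\mathcal K$, the Levi form of $\phi$ is at least a constant times $\ell^{-6}$, whereas all the changes are exponentially small. Where changes occur, $h'=1$ and $|d\log W|$ is bounded below. So $d\lambda$ is symplectic and the fibers of $W_1$ near $\partial E$ are symplectic. Also $\lambda-d^c\Phi=O(be^{-\ell^{1/2}})$, while $|d\Phi|$ is at least a constant times $b$ there. Hence the Liouville field points out of $E$.

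The same estimates hold with $\zeta$ replaced by $\tau\zeta$, $0\le\tau\le1$. So this is a deformation of the pair of §2.1, and (P1) holds.

Make the same changes to $\phi_s'$ to obtain $(E_s,\lambda_s)$. To deform it to the standard model, turn off $\zeta$, decrease $b$ to zero, and interpolate linearly to the toric potential. By Lemma 2.1, critical points stay in a compact set throughout. All the forms vanish on $L_+$, by conjugation symmetry. This proves (P5).

### 4.3. Wrapping

From now on $\ell$ is fixed and $b$ is large. On $L_+\cap E$, put
$$
y_i=\frac{b+\partial_{r_i}\tilde\phi}{b+\kappa_i},\qquad H(y)=\exp\operatorname{rmax}(\log y_1,\log y_2,\dots),
$$
where the regularized maximum has width $\ell^{-3}/b$. The function $H$ is homogeneous of degree one and nondecreasing in each variable. We have
$$b(1-H)=\min_i\delta_i+O(\ell^{-3}),$$
and $\partial_iH$ vanishes unless $\delta_i=\min_j\delta_j+O(\ell^{-3})$.

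Let $G=\gamma(H)$, where $0\le\gamma'\le1$. We ask that $\gamma'=1$ where $b(1-H)\le\ell^{-2}$, and that $\gamma'=0$ where $b(1-H)\ge2\ell^{-2}$. Along $L_+\cap\partial E$, the norm $|u|$ is comparable to $\ell^2$. So $\gamma'=1$ near there, by (3). Define
$$
\alpha_i=\frac{b}{b+\kappa_i}\,\partial_iG,\qquad a=\sum_i\alpha_ir_i,\qquad L^t=\{e^{\sqrt{-1}\,t\,a(p)}\,p:\ p\in L_+\cap E\}.
$$
Each $L^t$ is embedded, since it is a graph over $u$.

On the support of $\alpha_i$ we have $\delta_i\le3\ell^{-2}$. By (3), $u$ is then $c\ell$-deep for $r_i$, after decreasing $c$. So rotation by $r_i$ preserves all $|\tilde f|$ along the orbit, and the orbit stays where $\zeta=1$. It therefore also preserves $\Phi$ and $\lambda$. Its generator $\xi_i$ satisfies
$$\lambda(\xi_i)=\partial_{r_i}\tilde\phi+b=(b+\kappa_i)y_i.$$
Since $\lambda|_{L_+}=0$, the pullback of $\lambda$ to $L^t$ is
$$
t\sum_i\lambda(\xi_i)\,d\alpha_i=tb\sum_iy_i\,d(\partial_iG)=tb\;d\Big(\sum_iy_i\,\partial_iG-G\Big).
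$$
This is exact. By Euler's identity it vanishes where $\gamma'=1$. There the speed of the isotopy is $\sum\alpha_i\lambda(\xi_i)=bH>0$. This proves (P2).

The rays occurring in $a(p)$ lie in one cone, so the lifted argument of $\tilde f$ on $L^t$ is $t\,f^{\rm trop}(a)$. By Euler's identity again,
$$W^{\rm trop}(a)=\sum_i\alpha_i=\gamma'\cdot(1+O(1/b)).$$
This proves (P4).

A point of $L^t\cap L^{t'}$ comes from a point $p$ with $(t-t')a(p)=2\pi v$ for some $v\in N$. The ratio $\tilde f/f$ is close to $1$ on every $L^t$, so $f$ and $\tilde f$ have the same winding numbers. This proves (P3). ∎

## 5. Mirror symmetry

### 5.1. The positive locus

By (P2) and [GPS1, Lemma 3.29], the $L^t$ are cofinal wrappings of $L_+$ in both $E$ and $E_s$. Put $R=HW^*(L_+,L_+)$, computed in $E$.

**Proposition 5.1.** *The algebra $R$ is concentrated in degree zero, and has a basis satisfying the hypotheses of Proposition 3.2. Suppose $j\ge0$ and $|t-t'-2\pi j-\pi|\le\pi/2$, and let $b$ be large relative to $j$. Then $HF^*(L^t,L^{t'})\to R$ is injective, with image $R_j$.*

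*Proof.* Use domain-dependent compatible almost complex structures $I$ which are standard outside $\mathcal K$. Along $\partial E$, we require $\lambda\circ I$ to be a positive multiple of $d\Phi$. Every polygon with boundary on the $L^t$ meets the interior of $\mathcal K$, so generic choices are regular. By (P1), (P5) and [AS, Lemma 7.2], such polygons in $U$ stay in $E$, and those in $T_s$ stay in $E_s$. We perturb the $L^t$ slightly to make them transverse. Labels persist, since they are winding numbers.

*The filtration.* Consider a polygon with inputs labeled $v_1,\dots,v_d$ and output labeled $v_0$. By (P3), its intersection number with $\{f=0\}$ is
$$
f^{\rm trop}(v_1)+\dots+f^{\rm trop}(v_d)-f^{\rm trop}(v_0).\tag{4}
$$
This is the Stokes computation which gives the action formula, with $d\arg f$ in place of $\lambda$. Since $I$ is standard near $\{f=0\}$, the number (4) is nonnegative, and it is zero exactly when the polygon misses $\{f=0\}$.

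In particular, (4) vanishes for all the cluster variables of $T_s$ exactly when the polygon lies in $T_s$. These are precisely the polygons counted by Floer theory in $E_s$, with the same gradings and signs.

Write $w\preceq v$ if $f^{\rm trop}(w)\le f^{\rm trop}(v)$ for all $f\in\mathscr F$. This is a partial order, and each set $\{w: w\preceq v\}$ is finite. By (4), every downward closed set $\Sigma\subset N$ defines a subcomplex $CF_\Sigma(L^t,L^{t'})$.

Continuation elements are products of units for small time steps. For such steps all generators have label $0$, and the complexes in $E$ and $E_s$ coincide. So continuation preserves the filtration. Let $HW_\Sigma$ be the direct limit of the cohomologies of the $CF_\Sigma$.

*The graded pieces.* Let $v$ be maximal in a finite $\Sigma$. The quotient $CF_\Sigma/CF_{\Sigma\setminus v}$ is the part of the Floer complex in $E_s$ which lies in the homotopy class $v$. Here we identify $\pi_1(T_s)$ with $N$ using the tropicalized cluster variables.

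By (P5) and [Ab2], the wrapped Floer algebra of $L_+$ in $E_s$ is $\mathbb C[\pi_1T_s]$, in degree zero and graded by homotopy classes. So in the direct limit, our quotient has one-dimensional cohomology, in degree zero. By induction on $|\Sigma|$, the group $HW_\Sigma$ has dimension $|\Sigma|$, lies in degree zero, and injects into every larger one. Their union is $R$.

Choose $\theta_v\in HW_{\{w\preceq v\}}$ lifting the element $v$ of $\mathbb C[\pi_1T]$. These form a basis. Property (a) is (4). The coefficients in (b) and (c) are computed in $\mathbb C[\pi_1T]$ and $\mathbb C[\pi_1T_k]$ respectively, which proves those properties.

*Finite wrapping.* Under the hypothesis on $t-t'$, (P3) shows that all labels satisfy $W^{\rm trop}(v)\le j$. It also shows that further wrapping never produces a boundary intersection with such a label. So continuation is an isomorphism on each of these homotopy classes in $T$. Thus $HF^*(L^t,L^{t'})\to R_j$ is an isomorphism on graded pieces, and hence an isomorphism. ∎

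By Proposition 3.2, we have $R\cong\mathcal O(\check U)$.

**Corollary 5.2.** *The object $L_+$ split-generates $\operatorname{Fuk}(U)$.*

*Proof.* By Theorem 1.1, $L_+$ corresponds to a perfect complex on a smooth irreducible affine variety of dimension $n$. Its endomorphism algebra $R$ is finite over the functions on its support, and has dimension $n$. So the complex has full support, and it split-generates by [Ne]. ∎

### 5.2. Sections

Let $F\times[-\eta,\eta]$ be a Reeb neighborhood of $F_\pi$, with contact form $d\tau+\lambda_F$. Choose it inside the region $|\theta-\pi|<\pi/2$. The Reeb direction converges to parallel transport as $b\to\infty$. So we can arrange that the neighborhood contains all points of $\mathcal K\cap\partial E$ with $|\theta-\pi|\le\epsilon$, where $\epsilon>0$ is independent of $b$.

Suppose $\partial L\subset F\times(-\eta,0)$, and $\partial K$ misses $F\times(-\eta,0]$. The positive contact flow with Hamiltonian $-\tau$ carries $\partial L$ toward the core of the stop without meeting $\partial K$. This wrapping is cofinal [GPS1, Lemma 3.29], so
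$$
\operatorname{Hom}_{\mathcal C}(L,K)=HF(L,K).\tag{5}
$$
The symmetric statement holds for a second argument with boundary in $F\times(0,\eta)$.

For $k\in\mathbb Z$, let $L_k\in\mathcal C$ be $L^{2\pi k}$, for $b$ large relative to $|k|$. By (P4), this object does not depend on $b$, and $\sigma L_k\cong L_{k+1}$. The isotopy $L^t$ identifies every $qL_k$ with $L_+$.

Let $A=\bigoplus_{j\ge0}H^0(X,jD)$.

**Lemma 5.3.** *For $k\ge j$, we have $\operatorname{Hom}^*_{\mathcal C}(L_k,L_j)\cong A_{k-j}$, in degree zero and compatibly with composition. For every $K\in\mathcal C$, the space $\operatorname{Hom}^*(L_k,K)$ is finite dimensional, and naturally dual to $\operatorname{Hom}^*(K,L_{k+1}[n])$.*

*Proof.* Put $L'=L^{2\pi k+\pi-\epsilon/2}$ and $L''=L^{2\pi k+\pi+\epsilon/2}$. By (P4), these represent $L_k$ and $L_{k+1}$, and their boundaries lie in the two halves of the Reeb neighborhood.

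By (5) and Proposition 5.1, $q$ embeds $\operatorname{Hom}(L_k,L_j)$ in $R$ with image $R_{k-j}$. The basis $\theta_v$ may depend on $b$, but this image does not.

Suppose $A$ is generated in degrees at most $j_0$. Fix $\rho$ for one $b$ which is large relative to $j_0$. For any larger $b$, Proposition 3.2 expresses each $R_j$ as a sum of products of $R_1,\dots,R_{j_0}$, and these subspaces do not depend on $b$. So this one $\rho$ identifies all the images with the $A_{k-j}$.

For duality, let $c\in HF^0(L'',L')$ be the continuation element. It defines a functional on
$$\operatorname{Hom}^n(L_k,L_{k+1})=HF^n(L',L'')=HF^0(L'',L')^*.$$
Let $K$ be a Lagrangian, isotoped so that its boundary misses the Reeb neighborhood. By (5), composition followed by this functional is a pairing
$$HF(L',K)\otimes HF(K,L'')\to\mathbb C[-n].$$
By cyclic symmetry of triangles, it equals the Poincaré pairing composed with multiplication by $c$, which maps $HF(L',K)$ to $HF(L'',K)$. That map is an isomorphism, as the isotopy from $L'$ to $L''$ does not cross $\partial K$. So the pairing is perfect for Lagrangians, and hence for all objects of $\mathcal C$. ∎

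### 5.3. Embedding the Fano variety

The directed category on the $L_k$ has cohomology only in degree zero. So Lemma 5.3 gives a functor from perfect graded $A$-modules to $\mathcal C$, sending $A(-k)$ to $L_k$. Its right adjoint on ind-completions is
$$\Gamma(K)=\bigoplus_k\operatorname{Hom}(L_k,K).$$

**Proposition 5.4.** *This functor descends to a fully faithful functor $\operatorname{Coh}(X)\to\mathcal C$, sending $\mathcal O(-kD)$ to $L_k$.*

*Proof.* Let $A^\vee=\bigoplus_{k<0}A_{-1-k}^*$. By Kodaira vanishing and Serre duality, the only local cohomology of $A$ at the irrelevant ideal is $A^\vee$, in degree $n+1$. Hence
$$\operatorname{Ext}^{n+1}_{\rm gr}(A^\vee,A)=\operatorname{End}_{\rm gr}(A^\vee)=\mathbb C.$$
The complex $\bigoplus_kR\Gamma(X,kD)$ is the extension of $A^\vee[-n]$ by $A$ given by a nonzero class. By Lemma 5.3, $\Gamma(L_0)$ is also an extension of $A^\vee[-n]$ by $A$. We will show that it does not split.

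By Corollary 5.2, $\operatorname{Fuk}(U)=\operatorname{Perf}R$. Choose a point $p\in\check U$. By (F1), the module $\operatorname{Hom}(q(-),\mathcal O_p)$ is represented by some $P\in\mathcal C$, and $qP=\mathcal O_p$. The object $P$ is right orthogonal to $\ker q$, hence also left orthogonal by (F2). Thus $\operatorname{Hom}(P,L_0)=\operatorname{Hom}_R(\mathcal O_p,R)$. Choose a nonzero $\alpha:P\to L_0[n]$.

Put $\Gamma'(K)=\bigoplus_k\operatorname{Hom}(qL_k,qK)$. The section $s_D\in A_1$ defining $D$ acts invertibly on $\Gamma'(K)$. We have $\Gamma P=\Gamma'P$. The map $\Gamma'\alpha$ is nonzero, since $q\alpha\ne0$, and it factors as
$$\Gamma P\to\Gamma L_0[n]\to\Gamma'L_0[n].$$

Suppose $\Gamma L_0=A\oplus A^\vee[-n]$. The grading of $A$ is bounded below, so $A$ is derived $s_D$-complete. Hence there are no maps from $\Gamma P$ to any shift of $A$. The module $A^\vee$ is $s_D$-power torsion, so it has no maps to any shift of $\Gamma'L_0$. Then $\Gamma'\alpha=0$, a contradiction.

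So $\Gamma L_0\cong\bigoplus_kR\Gamma(X,kD)$, and the same argument applies to every $L_j$. By adjunction, the image of a perfect torsion module has no maps to any $L_j$. As it is generated by the $L_j$, it is zero. The functor therefore descends to $\operatorname{Perf}X$, and the same adjunction shows that it is fully faithful. ∎

### 5.4. Generation

Let $\mathcal D\simeq\operatorname{Coh}(X)$ be the image. It is smooth and proper, and Lemma 5.3 shows that morphism spaces between $\mathcal D$ and $\mathcal C$ are finite dimensional. So $\mathcal D$ is admissible. By the duality of Lemma 5.3, its left and right orthogonals agree. Thus
$$\mathcal C=\mathcal D\oplus\mathcal B.$$
The functor $\sigma$ permutes the $L_k$, so it preserves both summands.

Since $\sigma L_0\not\cong L_0$, we have $J^LL_0\ne0$. By Lemma 3.1 and Corollary 2.4, $J^L$ vanishes on $\mathcal B$. So every $B\in\mathcal B$ is left orthogonal to $\ker q$, and
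$$\operatorname{Hom}(qB,qL_0)=\operatorname{Hom}(B,L_0)=0.$$
Corollary 5.2 gives $qB=0$. Then $B$ is orthogonal to itself, so $B=0$.

We conclude that $\mathcal C\simeq\operatorname{Coh}(X)$. By construction, this equivalence identifies $q$ with restriction to $\check U$.

### 5.5. The fiber

We first identify the monad $JJ^L$. By [BO], the autoequivalence $\sigma$ of $\operatorname{Coh}(X)$ is a composite of a shift, an automorphism and a twist by a line bundle. It restricts to the identity on $\check U$, and $\sigma\mathcal O=\mathcal O(-D)$. So $\sigma$ is tensor product with $\mathcal O(-D)$, and the transformation $s$ of (F2) is a section of $\mathcal O(D)$.

The cones of $s$ generate $\ker q$, since $JK$ is a retract of $JJ^LJK$. So the divisor of $s$ has support exactly $D$. It is linearly equivalent to the reduced divisor $D$, hence equal to it.

Thus $JJ^L$ has kernel $\Delta_*\mathcal O_D$, with the quotient map as its unit. The convolution powers of this kernel lie in nonpositive degrees, and the kernel itself is a sheaf. So its algebra structure is determined by the multiplication on $H^0$, which is forced by the unit. The Barr–Beck theorem now gives $\operatorname{Mod}\mathcal P\simeq\operatorname{QCoh}(D)$.

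By Theorem 1.3, we obtain a fully faithful functor
$$\Psi:\mathcal E\to\operatorname{QCoh}(D),\qquad i_*\Psi=J,\qquad \Psi J^L=i^*.$$
The first identity shows that its image lies in $\operatorname{Coh}(D)$. The second shows that its image contains $\operatorname{Perf}(D)$.

The variety $D$ is the zero scheme of a section of an ample line bundle on a smooth variety. So thick subcategories of $\operatorname{Coh}(D)$ containing $\operatorname{Perf}(D)$ are classified by the set of points where their objects fail to be perfect [St, §7]. Since $\mathcal E$ has a split generator, the set for $\mathcal E$ is a closed subset $Z\subset\operatorname{Sing}D$.

Suppose $p$ is a closed point of $\operatorname{Sing}D\setminus Z$. Every object of $\mathcal E$ is perfect near $p$, so $\operatorname{Hom}(\Psi(-),\mathcal O_p)$ has finite-dimensional values. By (F1), it is represented by some $K\in\mathcal E$. The resulting map $\Psi K\to\mathcal O_p$ induces isomorphisms on morphisms from all perfect complexes, so it is an isomorphism. But $\mathcal O_p$ is not perfect at the singular point $p$, a contradiction.

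Hence $Z=\operatorname{Sing}D$, and $\Psi$ is an equivalence onto $\operatorname{Coh}(D)$. This completes the proof of Theorem 1.2. ∎

## References

[Ab1] M. Abouzaid, *Morse homology, tropical geometry, and homological mirror symmetry for toric varieties*, Selecta Math. 15 (2009).

[Ab2] M. Abouzaid, *On the wrapped Fukaya category and based loops*, J. Symplectic Geom. 10 (2012).

[AS] M. Abouzaid, P. Seidel, *An open string analogue of Viterbo functoriality*, Geom. Topol. 14 (2010).

[Au] D. Auroux, *Mirror symmetry and T-duality in the complement of an anticanonical divisor*, J. Gökova Geom. Topol. 1 (2007).

[AKO] D. Auroux, L. Katzarkov, D. Orlov, *Mirror symmetry for del Pezzo surfaces: vanishing cycles and coherent sheaves*, Invent. Math. 166 (2006).

[BCKS] V. Batyrev, I. Ciocan-Fontanine, B. Kim, D. van Straten, *Mirror symmetry and toric degenerations of partial flag manifolds*, Acta Math. 184 (2000).

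[BO] A. Bondal, D. Orlov, *Reconstruction of a variety from the derived category and groups of autoequivalences*, Compositio Math. 125 (2001).

[BK] M. Brion, S. Kumar, *Frobenius splitting methods in geometry and representation theory*, Birkhäuser, 2005.

[CGGLSS] R. Casals, E. Gorsky, M. Gorsky, I. Le, L. Shen, J. Simental, *Cluster structures on braid varieties*, J. Amer. Math. Soc. 38 (2025).

[CMMM] M.-W. Cheung, T. Magee, T. Mandel, G. Muller, *Valuative independence and cluster theta reciprocity*, arXiv:2505.09585.

[GS] B. Gammage, V. Shende, *Mirror symmetry for very affine hypersurfaces*, Acta Math. 229 (2022).

[Ga] S. Ganatra, *Symplectic cohomology and duality for the wrapped Fukaya category*, arXiv:1304.7312.

[GPS1] S. Ganatra, J. Pardon, V. Shende, *Covariantly functorial wrapped Floer theory on Liouville sectors*, Publ. Math. IHÉS 131 (2020).

[GPS2] S. Ganatra, J. Pardon, V. Shende, *Sectorial descent for wrapped Fukaya categories*, J. Amer. Math. Soc. 37 (2024).

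[GP] S. Ganatra, D. Pomerleano, *Symplectic cohomology rings of affine varieties in the topological limit*, Geom. Funct. Anal. 30 (2020).

[GHK] M. Gross, P. Hacking, S. Keel, *Birational geometry of cluster algebras*, Algebr. Geom. 2 (2015).

[GHKK] M. Gross, P. Hacking, S. Keel, M. Kontsevich, *Canonical bases for cluster algebras*, J. Amer. Math. Soc. 31 (2018).

[HK] P. Hacking, A. Keating, *Homological mirror symmetry for log Calabi–Yau surfaces*, Geom. Topol. 26 (2022).

[Ha] A. Hanlon, *Monodromy of monomially admissible Fukaya–Seidel categories mirror to toric varieties*, Adv. Math. 350 (2019).

[Hl] J. Hlavinka, *Functorial homological mirror symmetry for acyclic cluster varieties*, arXiv:2611.12751.

[HS1] M. Hu, V. Shende, *On sinks and mirrors*, arXiv:2611.11660.

[HS2] M. Hu, V. Shende, *Ice and mirrors*, arXiv:2611.21484.

[HS3] M. Hu, V. Shende, *Symplectomorphism invariance of the wrapped Fukaya category*, arXiv:2610.37808.

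[Jef] M. Jeffs, *Mirror symmetry and Fukaya categories of singular hypersurfaces*, Adv. Math. 397 (2022).

[Jel] Z. Jelonek, *On asymptotic critical values and the Rabier theorem*, Banach Center Publ. 65 (2004).

[KLS] A. Knutson, T. Lam, D. Speyer, *Projections of Richardson varieties*, J. Reine Angew. Math. 687 (2014).

[Ku] T. Kuwagaki, *The nonequivariant coherent-constructible correspondence for toric stacks*, Duke Math. J. 169 (2020).

[LU] Y. Lekili, K. Ueda, *Homological mirror symmetry for Milnor fibers via moduli of $A_\infty$-structures*, J. Topol. 15 (2022).

[Mc] M. McLean, *The growth rate of symplectic homology and affine varieties*, Geom. Funct. Anal. 22 (2012).

[Mi] G. Mikhalkin, *Decomposition into pairs-of-pants for complex algebraic hypersurfaces*, Topology 43 (2004).

[Ne] A. Neeman, *The chromatic tower for $D(R)$*, Topology 31 (1992).

[Pa] J. Pascaleff, *Floer cohomology in the mirror of the projective plane and a binodal cubic curve*, Duke Math. J. 163 (2014).

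[Pol] A. Polishchuk, *Extensions of homogeneous coordinate rings to $A_\infty$-algebras*, Homology Homotopy Appl. 5 (2003).

[Pom] D. Pomerleano, *Intrinsic mirror symmetry and categorical crepant resolutions*, arXiv:2103.01200.

[Se] P. Seidel, *Fukaya categories and deformations*, Proc. ICM 2002.

[Sp] P. Speissegger, *The Pfaffian closure of an o-minimal structure*, J. Reine Angew. Math. 508 (1999).

[St] G. Stevenson, *Subcategories of singularity categories via tensor actions*, Compositio Math. 150 (2014).

[Sy] Z. Sylvan, *Orlov and Viterbo functors in partially wrapped Fukaya categories*, arXiv:1908.02317.
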